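\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Endomorphism rings of Jacobians and ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of a complex curve. We bound the rank of $\End J$ by a
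polynomial in the exponent of its discriminant group, independently of the genus.
It follows that only finitely many rings of given discriminant are endomorphism
rings of Jacobians, and that for $m$ beyond an absolute constant no Jacobian is the
$m$th power of an abelian variety with endomorphism ring $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a complex curve\footnote{Curves are smooth, projective and connected,
unless they are given as images in an abelian variety. Subrings contain $1$.}
of genus $g\ge 1$, and let $J$ be its Jacobian. Which rings can occur as $\End J$?
We prove that these rings satisfy an analogue of the Hermite--Minkowski theorem:
they cannot be large without being highly ramified.

Let $R$ be an order in a semisimple $\Q$-algebra $B$. Write
$B\otimes\C\cong\prod_j M_{r_j}(\C)$, and let $\Trd\colon B\to\Q$ be the reduced
trace, the sum of the traces of the matrix factors. The dual lattice
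$$
  R^\#=\{x\in B : \Trd(xR)\subset\Z\}
$$
contains $R$, and the order of $R^\#/R$ is the absolute discriminant of $R$.
We define the \emph{degree} and the \emph{level} of $R$ by
$$
  r(R)=\sum_j r_j, \qquad N(R)=\text{the exponent of } R^\#/R .
$$
The rank of $R$ lies between $r(R)$ and $r(R)^2$. For the ring of integers of a
number field, $r$ is the usual degree and $N$ is the least positive integer in the
different. In general ramification does not bound the degree, since
\begin{equation}\label{morita}
  r(M_m(R))=m\,r(R), \qquad N(M_m(R))=N(R).
\end{equation}
For Jacobians it does.

\begin{theorem}\label{main}
There is an absolute constant $c$ with the following property. Let $J$ be the
Jacobian of a complex curve of any positive genus, and let $R$ be a subring of
$\End J$ stable under the Rosati involution, for instance $\End J$ itself. Then
$$
  r(R)\le c\,N(R)^{50}.
$$
If $R\otimes\Q$ is a simple algebra, then $r(R)\le c\,N(R)^5$.
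\end{theorem}

\begin{corollary}\label{cor1}
With $c$ as in the theorem:
\begin{enumerate}
\item Up to isomorphism, only finitely many rings of given level, or of given
discriminant, are endomorphism rings of complex Jacobians.
\item If a complex Jacobian $J$ is isogenous to a product of $s$ non-zero abelian
varieties, then $s\le c\,N(\End J)^{50}$.
\item If $A\ne0$ is a complex abelian variety and $A^m$ is isomorphic to a
Jacobian, ignoring polarisations, then $m\le c\,N(\End A)^{50}$. In particular
$m\le c$ if $\End A=\Z$, whatever the dimension of $A$.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor2}
Let $K$ be a subfield of $\C$, and $A/K$ an abelian variety for which the Galois
module $A[p]$ is absolutely irreducible for every prime $p$. If $m>c$, then $A^m$
is not $K$-isogenous to the Jacobian of a curve over $K$.
\end{corollary}

\begin{remark}
Ellenberg \cite{El} studies which algebras act on Jacobians, and constructs many
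examples from Galois covers. The obstructions closest to ours concern general
members of families. De Jong--Zhang \cite{dJZ} and Bainbridge--M\"oller \cite{BM}
show that the generic abelian variety with real multiplication is not a Jacobian
when $g\ge4$, and the preprint \cite{CO} treats all positive-dimensional special
subvarieties for $g\ge1000$. De Gaay Fortman and Schreieder \cite{dGFS} show that
no power of a very general principally polarised abelian variety of dimension at
least $4$ is isogenous to a Jacobian. Theorem \ref{main} applies to every
individual curve. To our knowledge it was not known before that $M_m(\Z)$ fails to
be the endomorphism ring of a Jacobian for some $m$.

The idea of detecting Jacobians through short periods is due to Buser and Sarnak
\cite{BS}, and was developed by Balacheff, Parlier and Sabourau \cite{BPS}. They
find periods of squared norm $O(\log g)$, and this order of growth cannot be
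improved. Most of our work goes into removing the dependence on $g$.
\end{remark}

\begin{remark}
The level is not an isogeny invariant, so the theorem restricts endomorphism
rings and not endomorphism algebras. In particular it does not answer the question
of Ekedahl and Serre \cite{ES} (see also \cite{Au}) whether Jacobians isogenous to
products of elliptic curves have bounded dimension. Corollary \ref{cor1}(2) bounds
their dimension in terms of the level. Our proof is analytic, and says nothing in
positive characteristic.
\end{remark}

The next two examples indicate what can be expected of a bound of this kind.

\begin{example}
Let $\Lambda$ be a positive definite unimodular lattice of rank $m$, and $A$ a
principally polarised abelian variety of dimension $d$. Then $A\otimes\Lambda$ is
principally polarised, and $\End\Lambda\cong M_m(\Z)$ is a Rosati-stable ring of
endomorphisms of degree $m$ and level $1$. As $A$ varies, $A\otimes\Lambda$ sweeps
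out a special subvariety of $\mathcal A_{md}$. For $m>c$ and every $d$, this
subvariety contains no Jacobian at all.

If $\End A=\Z$ and $\Lambda$ is indecomposable, say $\Lambda=D_m^+$ with $8\mid m$,
then $A\otimes\Lambda$ is indecomposable. So Theorem \ref{main} is false for
indecomposable principally polarised abelian varieties in general.
\end{example}

\begin{example}
For an odd prime $p$, the ring $\Z[\zeta_p]$ acts on the Jacobian of $y^2=x^p+1$.
It has degree $p-1$ and level $p$. So the exponents in Theorem \ref{main}, which we
have not tried to optimise, cannot be taken smaller than $1$.
\end{example}

\subsection*{Layout}
Two classes $\alpha,\beta\in H_1(C,\Z)$ give an integral linear form
$x\mapsto (x\alpha)\cdot\beta$ on $R$, and hence an element of $R^\#$. In
\S\ref{sexp} we prove a statement about bilinear maps on the cycles of expanding
graphs. In \S\ref{ssurf} we transfer it to Riemann surfaces (Theorem \ref{geom}),
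where it shows that many of these elements of $R^\#$ are short. Multiplied by the
level, they become endomorphisms of small norm. In \S\ref{sjac} we show that such
endomorphisms all factor through one curve of small genus, and deduce Theorem
\ref{main} and its corollaries. All constants implied by $\ll$ are absolute.

\section{Cycles in expanding graphs}\label{sexp}

\begin{notation}
Graphs are finite, may have loops and multiple edges, and come with an orientation
of each edge. For a graph with edge set $E$, the space of chains $\R^E$ carries the
standard Euclidean norm $|\cdot|$. A \emph{cycle} is an element of $\Z^E$ with zero
boundary. All our graphs have vertex degrees at most $\Delta$, an absolute constant
$\ge4$ provided by Proposition \ref{net}. We write $\lg x=1+\log_2x$ for $x\ge1$,
and fix $0<\delta\le1$.
\end{notation}

\subsection{Expanders}
We use the weak notion of expansion of Koml\'os and Szemer\'edi \cite{KS}, in the
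following form.

\begin{definition}
A graph with $n\ge1$ vertices is a \emph{$\delta$-expander} if every set of $a$
vertices with $1\le a\le n/2$ is joined to its complement by at least
$\delta a/(\lg a)^2$ edges. Such a graph is connected.
\end{definition}

The next lemma is a variant of the greedy construction of spanners \cite{ADDJS}.

\begin{lemma}\label{greedy}
Let $G$ be a connected graph with $n$ vertices whose edges are totally ordered.
There is a connected spanning subgraph $S$ with $\rk H_1(S,\Z)\le2\delta n$ and the
following property. Every edge $e\notin S$ lies in a $\delta$-expander
$\Gamma_e\subset G$ whose other edges belong to $S$ and precede $e$, and $\Gamma_e$
has a cycle $z_e$ in which $e$ has coefficient $1$.
\end{lemma}

\begin{proof}
Put $\varphi(k)=1+2\delta(1-1/\lg k)$ and $f(k)=k\varphi(k)-1\ge0$. As $\varphi$ is
increasing, for $1\le a\le b$ we have
\begin{equation}\label{super}
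  f(a+b)-f(a)-f(b)\ \ge\ 1+a\bigl(\varphi(2a)-\varphi(a)\bigr)
  \ \ge\ 1+\frac{\delta a}{(\lg a)^2}.
\end{equation}
Call a spanning subgraph \emph{sparse} if every non-empty set $A$ of vertices spans
at most $f(|A|)$ of its edges. Start with no edges, run through the edges of $G$ in
order, and add an edge to $S$ whenever the result is sparse.

Suppose $e$ is rejected. Then some set $A$ contains both ends of $e$ and spans more
than $f(|A|)-1$ of the edges accepted so far. Those edges form a sparse graph, so by
\eqref{super} they make $A$ into a $\delta$-expander. Adding $e$ gives $\Gamma_e$,
and a path between the ends of $e$ in the accepted edges gives $z_e$. This also
shows that the final graph $S$ is connected. It has at most $f(n)$ edges, so
$\rk H_1(S,\Z)\le f(n)-n+1\le2\delta n$.
\end{proof}

\subsection{Random paths}
All random variables below take finitely many values.

\begin{lemma}\label{paths}
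Let $v$ and $o$ be vertices of a $\delta$-expander. There are random integral chains
$P_v$ and $s_i,t_i$ $(0\le i<T)$ on a common probability space such that:
\begin{enumerate}
\item $\partial P_v=o-v$;
\item $P_v=\sum_i(s_i-t_i)$ with probability at least $199/200$;
\item each of $s_i$ and $t_i$ is $0$ or $\pm$ an edge, and for any given edge $a$ it
equals $\pm a$ with probability at most $q_i=4\exp(-c_0(\delta i)^{1/3})$.
\end{enumerate}
Here $c_0>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $n$ be the number of vertices. Put $\theta=\delta/\Delta\le\frac14$ and
$$
  h(x)=x+\theta\,\frac{x(1-x/n)}{(\lg x)^2}\qquad(1\le x\le n).
$$
Then $h(x)/x$ is decreasing and $h(n)=n$. Also $h$ is increasing, since the fraction
has derivative at least $-1-2/\log2>-4$. For a non-empty set $A$ of vertices let
$A^+$ consist of $A$ and its neighbours. Expansion, applied to the smaller of $A$ and
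its complement, gives $|A^+|\ge h(|A|)$.

Let $1\le k\le n$, and let $\mu$ be a probability measure giving each vertex mass at
most $1/k$. By the two monotonicity properties,
$$
  \mu(A)\le\min\Bigl(1,\frac{|A|}{k}\Bigr)\le\frac{h(|A|)}{h(k)}\le\frac{|A^+|}{h(k)}
$$
for all non-empty $A$. By the fractional form of Hall's marriage theorem, $\mu$ can
be transported, each piece of mass moving along at most one edge, to a measure giving
each vertex mass at most $1/h(k)$. So, with $k_0=1$ and $k_{i+1}=h(k_i)$, every vertex
is the start of a random walk, with pauses allowed, which at time $i$ is at any given
vertex with probability at most $1/k_i$.

If $k_i\le n/2$ then $\lg k_{i+1}\ge\lg k_i+\theta/(2(\lg k_i)^2)$, so that
$(\lg k_{i+1})^3\ge(\lg k_i)^3+\theta$. If $k_i>n/2$ then
$n-k_{i+1}\le(n-k_i)\bigl(1-\theta/(2(\lg n)^2)\bigr)$. Hence
$k_T\ge\frac{399}{400}n$ for some $T\ll(\lg n)^3/\theta$. Moreover
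$(\lg k_i)^3\gg\theta i$ for all $i\le T$: this was just shown if $k_i\le n/2$, and
otherwise $\lg k_i\ge\frac12\lg n$. So $2/k_i\le q_i$ for a suitable $c_0$.

At time $T$ the law of the walk is within total variation distance
$1-k_T/n\le1/400$ of the uniform measure. We may therefore couple the walks from $v$
and from $o$ so that they end at the same vertex with probability at least $199/200$.
Let $s_i$ and $t_i$ be their steps from time $i$ to time $i+1$. These satisfy (3),
since an edge has at most two ends. Put $P_v=\sum(s_i-t_i)$ if the walks end together,
and otherwise let $P_v$ be a fixed path from $v$ to $o$.
\end{proof}

\subsection{Bilinear maps}
The bound in the next proposition does not depend on the size of the graphs. The
second half of the proof is a majority argument of the kind used in linearity testing
\cite{BLR}.

\begin{proposition}\label{bilinear}
Let $\Gamma,\Gamma'$ be $\delta$-expanders with edge sets $E,E'$. Let $V$ be a
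Euclidean space of dimension at most $D$, and $\Phi\colon\R^E\times\R^{E'}\to V$ a
bilinear map with $|\Phi(x,x')|\le|x|\,|x'|$. Put $L_0=c_1\delta^{-2}(\lg D)^6$, for a
suitable absolute constant $c_1$. If a linear form $\lambda$ on $V$ vanishes on
$\Phi(z,z')$ for all cycles $z,z'$ with $|\Phi(z,z')|\le L_0$, then it vanishes on
$\Phi(z,z')$ for all cycles $z,z'$.
\end{proposition}

\begin{proof}
Put $b=\lambda\circ\Phi$. Fix base vertices of $\Gamma$ and $\Gamma'$, and let $P_v$
and $P'_{v'}$ be as in Lemma \ref{paths}. Let $a$ be an edge of $\Gamma$ from $v$ to
$w$, or else let $a=0$ and $v=w$. Choose $a',v',w'$ similarly in $\Gamma'$. Consider
the random cycles
$$
  \alpha=a+P_w-P_v,\qquad \alpha'=a'+P'_{w'}-P'_{v'},
$$
where the four random chains are independent, even when $v=w$ or $v'=w'$. We claim that
\begin{equation}\label{mostly}
  b(\alpha,\alpha')=0\quad\text{with probability at least }39/40 .
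\end{equation}

For any edge $x\in E$, each coordinate of $\Phi(x,\cdot)$ in an orthonormal basis of
$V$ is a linear form of norm at most $1$. Hence $\sum_{x'\in E'}|\Phi(x,x')|^2\le D$,
and likewise with the two graphs interchanged. So if $s$ and $s'$ are independent
steps in $\Gamma$ and $\Gamma'$, of indices $i$ and $j$, then
$$
  \mathbb E\,|\Phi(s,s')|\le\min\Bigl(1,\sqrt{Dq_{\max(i,j)}}\Bigr).
$$
This remains true if we count $a$ and $a'$ as steps of index $0$. The sum of
$|\Phi(s,s')|$ over all the steps attached to $\alpha$ and to $\alpha'$ therefore has
expectation
$$
  \ll\ \sum_{m\ge0}(m+1)\min\bigl(1,\sqrt{Dq_m}\bigr)\ \ll\ \delta^{-2}(\lg D)^6 .
$$
For $c_1$ large, this sum exceeds $L_0$ with probability at most $1/200$. Outside a
further event of probability at most $4/200$ it is an upper bound for
$|\Phi(\alpha,\alpha')|$. This proves \eqref{mostly}.

We apply \eqref{mostly} three times. First take $a=a'=0$. Fixing suitable values for
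one of the two copies of $P_v$ and one of the two copies of $P'_{v'}$, we find real
functions $\xi_{vv'}$ and $\xi'_{vv'}$ such that
\begin{equation}\label{split}
  b(P_v,P'_{v'})=\xi_{vv'}(P_v)+\xi'_{vv'}(P'_{v'})
  \quad\text{with probability at least }39/40 .
\end{equation}

Next let $a$ be an edge from $v$ to $w$, let $a'=0$, and put
$$
  Y_{a,v'}=b(a,P'_{v'})+\xi'_{wv'}(P'_{v'})-\xi'_{vv'}(P'_{v'}).
$$
When the four relevant instances of \eqref{split} hold, $b(\alpha,\alpha')$ is the
difference of two independent copies of $Y_{a,v'}$. So these copies agree with
probability at least $35/40$, and $Y_{a,v'}$ takes some value $y(a,v')$ with
probability at least $35/40$. Symmetrically, for an edge $a'$ from $v'$ to $w'$,
$$
  b(P_v,a')+\xi_{vw'}(P_v)-\xi_{vv'}(P_v)
$$
takes some value $y'(v,a')$ with probability at least $35/40$.

Finally let both $a$ and $a'$ be edges, and expand $b(\alpha,\alpha')$. Outside an event
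of probability at most $(1+4+4\cdot5)/40<1$, we obtain
$$
  0=b(a,a')+y(a,w')-y(a,v')+y'(w,a')-y'(v,a').
$$
Nothing in this equation is random, so it holds. Multiply it by the coefficients of $a$
in a cycle $z$ and of $a'$ in a cycle $z'$, and sum. The terms in $y$ cancel because
$\partial z'=0$, and those in $y'$ because $\partial z=0$. Hence $b(z,z')=0$.
\end{proof}

\section{Homology of Riemann surfaces}\label{ssurf}

\begin{notation}
For a compact Riemann surface $X$, write $\omega$ or $\omega_X$ for the intersection form
on $H_1(X,\R)$. Real harmonic $1$-forms have the norm
$\|\eta\|^2=\int_X\eta\wedge*\eta$, and the \emph{Hodge norm} on $H_1(X,\R)$ is the dual
norm $\|\alpha\|=\sup_{\eta\ne0}|\int_\alpha\eta|/\|\eta\|$. It equals the norm of the
harmonic Poincar\'e dual of $\alpha$, and
$|\omega(\alpha,\beta)|\le\|\alpha\|\,\|\beta\|$.
\end{notation}

\begin{theorem}\label{geom}
Let $X$ have genus $g\ge2$, and let $0<\varepsilon\le1$. Let $V$ be a Euclidean space of
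dimension at most $D$, and
$$
  \Phi\colon H_1(X,\R)\times H_1(X,\R)\longrightarrow V
$$
a bilinear map with $|\Phi(\alpha,\beta)|\le\|\alpha\|\,\|\beta\|$. Put
$L=c_2\,\varepsilon^{-2}(\lg D)^6$, for a suitable absolute constant $c_2\ge1$. Suppose
that a linear form $\lambda$ on $V$ vanishes on $\Phi(\alpha,\beta)$ whenever
$\alpha,\beta\in H_1(X,\Z)$ and $|\Phi(\alpha,\beta)|\le L$. Then the bilinear form
$\omega-\lambda\circ\Phi$ has rank at least $(2-\varepsilon)g$.
\end{theorem}

We model $X$ by a graph. On the thick part this is a net, as in \cite[\S2]{BPS}, and each
thin collar contributes a single edge.

\begin{proposition}\label{net}
There is an absolute constant $\Delta\ge4$ as follows. For $X$ of genus $g\ge2$ there is
a connected graph $G$, with at most $\Delta g$ vertices and degrees at most $\Delta$, and
a piecewise smooth map $G\to X$ which is surjective on $H_1(\cdot,\Z)$. Each edge $e$ is
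either \emph{short}, with weight $M_e=1$, or \emph{long}, with a weight $M_e>1$ and a
class $\gamma_e\in H_1(X,\Z)$. Moreover:
\begin{enumerate}
\item for long $e,e'$ we have $\omega(\gamma_e,\gamma_{e'})=0$, and $\omega(z,\gamma_e)$
is the coefficient of $e$ in $z$ for every cycle $z$ of $G$;
\item $\|\gamma_e\|^2\le1/M_e$ for long $e$;
\item $\sum_e M_e^{-1}\bigl|\int_e\eta\bigr|^2\le\Delta\|\eta\|^2$ for every harmonic
$1$-form $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give $X$ its hyperbolic metric, of area $4\pi(g-1)$. We recall the collar theorem
\cite[Thms.\ 4.1.1, 4.1.6]{Bu}. The simple closed geodesics $\gamma$ of length
$l\le1/10$ have disjoint collars $\cosh x<\coth(l/2)$, with metric
$dx^2+l^2\cosh^2x\,dt^2$ for $t\in\R/\Z$. The injectivity radius is at least $1/20$
outside these collars, and inside one of them its hyperbolic sine is $\sinh(l/2)\cosh x$.
Let $T_\gamma$ be the part of the collar where $l\cosh x<1$, and let $Y$ be the complement
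of all the $T_\gamma$. Then $X$ has injectivity radius at least $1/20$ at every point of
$Y$. The boundary of $T_\gamma$ is at distance more than $2$ from $\gamma$, and at least
$\log2$ from the boundary of the collar.

Put $\rho=1/200$. The vertices of $G$ are a maximal subset of $Y$ with mutual distances at
least $\rho$ in $X$. Join two vertices at distance at most $3\rho$ by a short edge, the
shortest geodesic between them. For each $\gamma$ add one long edge $e$: it crosses
$T_\gamma$ along a segment on which $t$ is constant, and is continued at each end to a
vertex by a geodesic of length at most $\rho$. Put $\gamma_e=\gamma$ and
$M_e=(2/l)\arccos l>1$. The geodesics $\gamma$ are disjoint, and $\gamma_e$ is crossed once
by $e$ and met by no other edge. This gives (1), for a suitable orientation of $\gamma_e$.

The discs of radius $\rho/2$ about the vertices are embedded and disjoint. Comparing areas,
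there are $\ll g$ vertices, the discs of radius $5\rho$ about them have bounded overlap, and
each vertex lies on boundedly many short edges. A vertex lies on at most one long edge,
since it then belongs to the corresponding collar.

Any path in $X$ between vertices is homotopic to a succession of long edges and paths in the
$\rho$-neighbourhood of $Y$; we may take each of the latter to be a path in $Y$, preceded and
followed by geodesics of length at most $\rho$. Cut the paths in $Y$ into arcs of length at
most $\rho$, and move each division point to a vertex within distance $\rho$. Consecutive
vertices are equal or joined by a short edge, and the homotopy class does not change, since
discs of radius $10\rho$ about points of $Y$ are embedded. So $G$ is connected and
$H_1(G,\Z)\to H_1(X,\Z)$ is onto.

Let $\eta$ be harmonic. Locally $\eta=\operatorname{Re}(f\,dz)$ with $f$ holomorphic. By the
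mean value inequality, the integral of $\eta$ along a geodesic of length at most $3\rho$
from a vertex has square $\ll\int\eta\wedge*\eta$, taken over the disc of radius $5\rho$
about that vertex. By bounded overlap, the short edges and the end pieces of the long edges
contribute $\ll\|\eta\|^2$ to (3).

On a collar use the conformal coordinate $z=t+is$, where $ds=dx/(l\cosh x)$. Then $T_\gamma$
is the cylinder $|s|<M_e/2$, and the collar is
$$
  |s|<l^{-1}\arccos\tanh(l/2).
$$
The right hand side exceeds $M_e/2$ by $l^{-1}(\arcsin l-\arcsin\tanh(l/2))\ge1/2$. So we may
apply the mean value inequality to flat discs of radius $1/2$ centred on the crossing segment.
Together with Cauchy--Schwarz it gives
$$
  \Bigl(\int_{-M_e/2}^{M_e/2}|f|\,ds\Bigr)^2\le M_e\int_{-M_e/2}^{M_e/2}|f|^2ds
  \ll M_e\int_{\text{collar}}\eta\wedge*\eta .
$$
The collars are disjoint, so (3) follows. Finally, $|\int_\gamma\eta|^2\le\int_0^1|f|^2dt$ on
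every circle of constant $s$. Averaging over $|s|<M_e/2$ gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{geom}]
Take $G$ from Proposition \ref{net}. For a real chain $x$ of $G$ let $u(x)\in H_1(X,\R)$ be the
class with the same integrals as $x$ against all harmonic forms. If $x$ is a cycle, this is its
homology class, which we also denote by $x$. By (3) and Cauchy--Schwarz,
\begin{equation}\label{ubound}
  \|u(x)\|^2\le\Delta\sum_eM_ex_e^2 .
\end{equation}
Order the edges by non-decreasing weight, and apply Lemma \ref{greedy} with
$\delta=\varepsilon/(8\Delta)$. Then $\sigma=\rk H_1(S,\Z)\le\varepsilon g/4$, and $H_1(G,\Z)$ is
generated by $H_1(S,\Z)$ and the $z_e$ for $e\notin S$. The edges of $\Gamma_e$ have weight at
most $M_e$. Choose $c_2$ so that $L\ge\Delta L_0$. Then $b=\lambda\circ\Phi$ satisfies:
\begin{itemize}
\item[(a)] $b(z_e,z_{e'})=0$ for short edges $e,e'\notin S$;
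\item[(b)] $b(z_e,\gamma_f)=b(\gamma_f,z_e)=0$ for $e\notin S$ and long $f$ with $M_e\le M_f$;
\item[(c)] $b(\gamma_f,\gamma_{f'})=0$ for long edges $f,f'$.
\end{itemize}
For (a), apply Proposition \ref{bilinear} to $\Gamma_e$, $\Gamma_{e'}$ and the map
$\Delta^{-1}\Phi(u(x),u(x'))$. For (b), apply it to $\Gamma_e$, the graph consisting of one loop,
and the map $(x,t)\mapsto\Delta^{-1}\Phi(u(x),t\gamma_f)$, and then with the arguments of $\Phi$
interchanged. These maps have norm at most $1$, by \eqref{ubound} and Proposition \ref{net}(2).
Part (c) holds because $|\Phi(\gamma_f,\gamma_{f'})|\le1$.

Let $f_1,\dots,f_k$ be the long edges outside $S$, in order. Let $Z\subset H_1(X,\R)$ be the span
of the $z_e$ for short $e\notin S$, and let $U$ be a complement in $Z$ to the radical of
$\omega|_Z$. Consider the list formed by the $\gamma_{f_i}$, a basis of $U$, and the $z_{f_i}$. By
(a)--(c) and Proposition \ref{net}(1), the matrix of $\omega-b$ on this list is
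$$
  \begin{pmatrix}0&0&T_1\\0&\omega|_U&*\\T_2&*&*\end{pmatrix},
$$
where $T_1$ and $T_2$ are triangular with $\pm1$ on the diagonal. Hence
$\rk(\omega-b)\ge2k+\dim U$.

Let $\tau$ be the dimension of the isotropic subspace spanned by all the $\gamma_f$, and let $W$ be
its orthogonal for $\omega$. Then $W$ has codimension $\tau$, it contains $Z$, and $\omega|_W$ has
rank $2g-2\tau$. The quotient by $W$ is spanned by the $z_{f_i}$ and the cycles of $S$, so
$k\ge\tau-\sigma$. A class in $W$ is represented by a real cycle of $G$ without long edges, and so
lies in the span of $Z$ and the cycles of $S$. Thus $Z$ has codimension at most $\sigma$ in $W$, and
$\dim U\ge2g-2\tau-2\sigma$. Altogether
\[
  \rk(\omega-b)\ge2g-4\sigma\ge(2-\varepsilon)g.\qedhere
\]
\end{proof}

\section{Endomorphisms of Jacobians}\label{sjac}

\begin{notation}
Let $C$, $J$ and $R$ be as in Theorem \ref{main}, and put $N=N(R)$, $B=R\otimes\Q$ and
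$H=H_1(C,\Z)$. The Rosati involution $\dagger$ is the adjoint both for $\omega$ and for the Hodge
inner product on $H_\R$. In particular $B$ is semisimple. We write $\Tr x$, $\rk x$ and
$|x|_\infty$ for the trace, rank and operator norm of an endomorphism $x$ of $H_\R$.

Fix an Abel--Jacobi map $\iota\colon C\to J$. For a non-empty set $\cF$ of non-zero endomorphisms
of $J$, let $\pi\colon C\to C_\cF$ be the map of curves for which $\C(C_\cF)$ is the compositum in
$\C(C)$ of the function fields of the images $f(\iota(C))$, $f\in\cF$. Each $f\circ\iota$ factors
through $\pi$, so each $f$ factors through $\pi_*\colon J\to\operatorname{Jac}C_\cF$. Therefore
\begin{equation}\label{codim}
  \operatorname{codim}\bigcap_{f\in\cF}\ker(f\,|\,H_\Q)\ \le\ 2g(C_\cF).
\end{equation}
\end{notation}

We use the following results of Debarre \cite[Prop.\ 4.1, Thm.\ 5.1]{De}. Let $Z$ be an irreducible,
possibly singular, curve of degree $d$ which generates a polarised complex abelian variety of
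dimension $n$. Then $d\ge n$, and if $n>1$ the geometric genus of $Z$ is less than
$(2d-1)^2/(2(n-1))$. So for every $n\ge1$ this genus is at most $4d^2/n$.

\begin{lemma}\label{castel}
Suppose that $|f|_\infty\le\Lambda$ and $\Tr(f^\dagger f)\le\tau$ for all $f\in\cF$. Then
$$
  \deg\pi\le\Lambda^2,\qquad g(C_\cF)\le2k^2\tau\Lambda^2,
  \qquad\text{where }k=\min(|\cF|,\lg\Lambda^2).
$$
\end{lemma}

\begin{proof}
Take $f_1,\dots,f_j\in\cF$, and put $\phi=(f_1,\dots,f_j)\colon J\to J^j$ and
$v=\sum f_i^\dagger f_i$. The curve $Z=\phi(\iota(C))$ generates $\phi(J)$, which has dimension
$n=\frac12\rk v$. The product polarisation of $J^j$ pulls back to a class of degree $\frac12\Tr v$
on $C$, by Matsusaka's formula \cite[(3.4)]{De}. So if $Z$ has degree $d$ and $C\to Z$ has degree $m$,
then
$$
  md=\tfrac12\Tr v\le\min(\tfrac12j\tau,\ nj\Lambda^2).
$$
For $j=1$ the inequality $d\ge n$ gives $m\le\Lambda^2$, and hence $\deg\pi\le\Lambda^2$. Enlarging
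a subfield of $\C(C)$ at least halves its index, so $C_\cF$ is the normalisation of $Z$ for some
choice with $j\le k$. Its genus is at most $4d\cdot d/n\le2k^2\tau\Lambda^2$.
\end{proof}

Let $e$ be a primitive central idempotent of $B$. So is $e^\dagger$, and $\Tr(e^\dagger e)>0$, whence
$e^\dagger=e$. For $y\in R$ the element $ey$ is integral over $\Z$, so $\Trd(ey)\in\Z$. Thus
$e\in R^\#$, and $Ne\in R$.

\begin{lemma}\label{blocks}
The algebra $B$ has at most $4N^4(\lg N^2)^3$ simple factors.
\end{lemma}

\begin{proof}
List the primitive central idempotents $e_1,\dots,e_s$ by non-decreasing rank. Put $k=\lg N^2$, and
let $C_i$ be the curve attached to $\{Ne_1,\dots,Ne_i\}$. By Lemma \ref{castel} we have
$g(C_i)\le2k^2N^4\rk e_i$, and the fields $\C(C_i)$ form an increasing chain of subfields of index at
most $N^2$ in $\C(C)$. This chain has at most $k$ distinct members. If $C_i=C_j$ with $i\le j$, then
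by \eqref{codim}
$$
  (j-i+1)\rk e_i\le\rk(e_1+\dots+e_j)\le2g(C_j)=2g(C_i)\le4k^2N^4\rk e_i .
$$
So each member occurs at most $4k^2N^4$ times.
\end{proof}

\begin{proposition}\label{block}
Let $Be$ be a simple factor of $B$, and $r_e=\Trd(e)$ its degree. Then $r_e\ll N^{45}$. If $e=1$ then
$r_e\ll N^5$.
\end{proposition}

\begin{proof}
Give $B_\R$ the Euclidean norm $|x|^2=\Trd(x^\dagger x)$. The eigenvalues of $x^\dagger x$ on $H_\R$
are non-negative and are the roots of its reduced characteristic polynomial, so $|x|_\infty\le|x|$.
As $Be$ is simple and $H_\Q$ is a rational representation, on $Be$ we have $\Tr=w\Trd$ with
$w=\rk e/r_e$.

For $\alpha,\beta\in H_\R$ define $F(\alpha,\beta)\in B_\R$ by
$$
  \Trd\bigl(F(\alpha,\beta)\,y\bigr)=\omega(y\alpha,\beta)\qquad\text{for all }y\in B_\R .
$$
Then $F(H,H)\subset R^\#$ and $F(e\alpha,e\beta)\in B_\R e$. Taking $y=F^\dagger$ gives
$|F|^2\le|F|_\infty\|\alpha\|\,\|\beta\|$, so that
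\begin{equation}\label{Fbound}
  |F(\alpha,\beta)|\le\|\alpha\|\,\|\beta\|.
\end{equation}

We now choose a quotient $\pi\colon C\to X$ and two parameters:
$$
\begin{array}{llll}
  X=C,&\varepsilon=1,&N'=N&\text{if }e=1,\\[2pt]
  X=C_{\{Ne\}},&\varepsilon=1/(4N^4),&N'=N^3&\text{otherwise.}
\end{array}
$$
In both cases $\varepsilon g(X)\le\frac12\rk e$, using Lemma \ref{castel} in the second. Let
$m=\deg\pi$. The transfer $\pi^*\colon H_1(X,\R)\to H_\R$ multiplies intersection numbers and squared
norms by $m$, and $\pi_*\pi^*=m$. Since $e$ is self-adjoint and kills $\ker\pi_*$, its image lies in
that of $\pi^*$. If $g(X)=1$ this gives $r_e\le\rk e\le2$, so assume that $g(X)\ge2$. Define
$$
  \Phi\colon H_1(X,\R)\times H_1(X,\R)\to B_\R e,\qquad
  \Phi(\alpha,\beta)=m^{-1}F(e\pi^*\alpha,e\pi^*\beta).
$$
By \eqref{Fbound}, $|\Phi(\alpha,\beta)|\le\|\alpha\|\,\|\beta\|$. For integral $\alpha,\beta$ we have
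$N'\Phi(\alpha,\beta)\in R$. This is clear if $e=1$. Otherwise $Ne=h\pi_*$ for a homomorphism
$h\colon H_1(X,\Z)\to H$. Then $e\pi^*=(m/N)h$, so $\Phi(\alpha,\beta)=mN^{-2}F(h\alpha,h\beta)$ lies in
$N^{-2}R^\#$.

Take $L$ from Theorem \ref{geom} with $D=r_e^2$, and put
$$
  \Lambda=N'L,\qquad \cF=\{f\in R\cap Be : 0<|f|\le\Lambda\}.
$$
The common kernel of the finite set $\cF$ is the kernel of the self-adjoint element
$\sum_{f\in\cF}f^\dagger f$, and the orthogonal projector onto it is a rational polynomial in this
element. Let $p\in Be$ be the product of that projector with $e$, and let $\lambda(x)=\Trd(xp)$. As
$fp=0$ for $f\in\cF$, the form $\lambda$ satisfies the hypothesis of Theorem \ref{geom}. On the other
hand
$$
  \lambda(\Phi(\alpha,\beta))=m^{-1}\omega(p\pi^*\alpha,\pi^*\beta),
$$
which equals $\omega_X(\alpha,\beta)$ for all $\beta$ whenever $\pi^*\alpha$ is in the image of $p$. So
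the left kernel of $\omega_X-\lambda\circ\Phi$ has dimension at least $\rk p$, and the theorem gives
$$
  \rk p\le\varepsilon g(X)\le\tfrac12\rk e .
$$

Hence the common kernel of $\cF$ has codimension $\rk e-\rk p\ge\frac12\rk e$. In particular $\cF$ is
not empty. By \eqref{codim} and Lemma \ref{castel} with $\tau=w\Lambda^2$,
$$
  \tfrac12wr_e=\tfrac12\rk e\le2g(C_\cF)\le4w\Lambda^4(\lg\Lambda^2)^2 ,
$$
that is, $r_e\le8\Lambda^4(\lg\Lambda^2)^2$. If $e=1$ then $\Lambda\ll N(\lg r_e)^6$, and in general
$\Lambda\ll N^{11}(\lg r_e)^6$. Up to fixed powers of $\lg N$ and $\lg r_e$, the degree $r_e$ is
therefore at most $N^4$, respectively $N^{44}$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $B$ is simple, the theorem is Proposition \ref{block} with $e=1$. In general $r(R)=\sum_er_e$. The sum
has $\ll N^5$ terms by Lemma \ref{blocks}, and each is $\ll N^{45}$.
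\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
(1) The level divides the discriminant, so it is enough to fix $N$. By the theorem, $\dim B$ is bounded.
If $O\supset R$ is a maximal order, then $O\subset O^\#\subset R^\#$, so $N$ kills $O^\#/O$ and
$NO\subset R\subset O$. Thus at the primes not dividing $N$ the centre of $B$ is unramified and $B$ is
split over its centre \cite[\S25]{Re}. By Hermite's theorem and the classification of simple algebras by
local invariants, there are finitely many possible $B$. Each has finitely many conjugacy classes of
maximal orders, by the Jordan--Zassenhaus theorem \cite[\S26]{Re}, and there are finitely many rings
between $NO$ and $O$.

(2) Here $\End J\otimes\Q$ contains $s$ orthogonal non-zero idempotents, so $r(\End J)\ge s$.

(3) Apply the theorem to $\End A^m=M_m(\End A)$ and use \eqref{morita}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
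Suppose that a Jacobian $J/K$ is $K$-isogenous to $A^m$. The ring $R=\End_KJ$ is a Rosati-stable subring
of $\End J_\C$. By Burnside's theorem and Nakayama's lemma, the Galois group of $K$ spans
$\End_{\Z_p}T_pA$ for every $p$. Hence $\End_KA=\Z$ and $R\otimes\Q\cong M_m(\Q)$. By Morita equivalence
the Galois-stable lattice $T_pJ$ in $T_pA\otimes\Q_p^m$ has the form $T_pA\otimes\Lambda_p$ for a lattice
$\Lambda_p\subset\Q_p^m$. The ring $R\otimes\Z_p$ consists of the elements of $M_m(\Q_p)$ which preserve
$T_pJ$, so it is $\End\Lambda_p\cong M_m(\Z_p)$. Therefore $N(R)=1$ and $r(R)=m$, and Theorem \ref{main}
gives $m\le c$.
\end{proof}

\end{document}
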